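# Nearly maximal extension complexity in fixed dimension and for the correlation polytope

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kwan, Sauermann and Zhao conjectured that, in any fixed dimension, every polytope with $n$ vertices has extension complexity $O(\sqrt n)$. We disprove this in dimension 14. In every fixed dimension $d$ we give explicit polytopes with extension complexity $\Omega_d(n^{1-O(1/\sqrt d)})$. The same argument shows that the correlation polytope on $m$ variables has extension complexity at least $2^m/m^{O(1)}$. This improves the $1.5^m$ bound of Kaibel and Weltge and is optimal up to the polynomial factor.

## 1. Introduction

The *extension complexity* $\operatorname{xc}(P)$ of a polytope $P$ is the least number of facets of a polytope that projects onto $P$. It is at most the number of vertices of $P$. The *nonnegative rank* $\operatorname{rk}_+M$ is the least number of nonnegative rank-one matrices that sum to $M$.

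### Previous results

To my knowledge, the best previous bounds are as follows.

**Fixed dimension.** Generic $n$-vertex polytopes have extension complexity $\Omega(\sqrt n)$, by Fiorini, Rothvoß and Tiwary [6] and Padrol [11]. No larger order of growth was known in any fixed dimension. Shitov [15] proved the upper bound $O(n^{2/3})$ for polygons.

Kwan, Sauermann and Zhao [10] proved the upper bound $O(\sqrt n)$ for polygons inscribed in a circle and for two models of random polytopes. They proposed the conjecture, which they called ambitious, that it holds for all polytopes of any fixed dimension.

**Rank versus nonnegative rank.** Answering a question of Hrubeš, the same authors constructed $n\times n$ matrices with
$$\operatorname{rk}_+M/\operatorname{rk}M\ge n^{1-O(\log\log n/\sqrt{\log n})}.$$
Their bound on the rank is $\exp(O(\sqrt{\log n}\log\log n))$.

**The correlation polytope.** The polytope $\mathrm{COR}(m)=\operatorname{conv}\{vv^{\mathsf T}:v\in\{0,1\}^m\}$ is linearly isomorphic to the cut polytope of $K_{m+1}$. Fiorini, Massar, Pokutta, Tiwary and de Wolf [5] proved $\operatorname{xc}(\mathrm{COR}(m))=2^{\Omega(m)}$. Kaibel and Weltge [8] proved the lower bound $1.5^m$. Both proofs use the partial unique-disjointness matrix. Sergeev [14] recently showed that this matrix has covering number $1.5^m m^{O(1)}$ and a completion of nonnegative rank $O(1.89^m)$. It therefore cannot by itself give base 2.

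### New results

Below, $C$ denotes an absolute constant, which may differ between statements.

**Theorem 1.** Let $L\ge2$ and $k\le L$. Let $A\subset\mathbb R^k$ consist of $n$ unit vectors such that $\operatorname{dist}(a,\mathbb Ra')\ge1/L$ for all distinct $a,a'\in A$. Then there is a set $X\subset\mathbb R^k$ of $n$ vectors such that
$$\operatorname{rk}_+\big(\langle a,x\rangle^2\big)_{a\in A,\,x\in X}\ \ge\ n/L^{C}.$$

For a finite set $V\subset\mathbb R^m$, put
$$Q(V)=\operatorname{conv}\{(v,vv^{\mathsf T}):v\in V\}.$$
This polytope has dimension at most $m(m+3)/2$. Every polynomial of degree at most two in $v$ defines an affine function on it. The functions $|v-v_0|^2$ show that it has exactly $|V|$ vertices.

**Theorem 2.** Every $V\subseteq\{0,\dots,N-1\}^m$ with $|V|\ge2$ satisfies
$$\operatorname{xc}(Q(V))\ge |V|/(mN)^C.$$
Moreover:

1. For all $d,n\ge2$ there is an explicit $n$-vertex polytope of dimension at most $d$ with extension complexity at least $c_d\,n^{1-C/\sqrt d}$, where $c_d>0$.
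2. For $m\ge2$, we have $2^m/m^C\le\operatorname{xc}(\mathrm{COR}(m))\le2^m$.
3. There are nonnegative $n\times n$ matrices of rank $O(\log^2n)$ and nonnegative rank $\Omega(n/\log^Cn)$. For every fixed $\varepsilon\in(0,1)$, there are also ones of rank $O(\varepsilon^{-2})$ and nonnegative rank $\Omega_\varepsilon(n^{1-\varepsilon})$.

The constant $C$ is large, so we give a separate argument in a small dimension.

**Theorem 3.** Let $H$ consist of $n$ independent uniform points of $[0,1]^4$. With probability $1-o(1)$, the 14-dimensional polytope $Q(H)$ satisfies
$$\operatorname{xc}(Q(H))=\Omega(n^{3/5}/\log^3n).$$

### Method and credit

The starting point is Afshani and Cheng's lower bound for simplex range reporting [1]. They use incidences between grid points and hyperplanes, and observe that control of *pairs* is enough for a sharp bound: two points lie on few common hyperplanes. We transfer this principle to nonnegative factorizations. Incidences become near-incidences, and their pair bound becomes an almost-orthogonality statement, Lemma 4.

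Pair estimates alone are insufficient here, because they control only high frequencies. The additional step concerns the low frequencies. A nonnegative factor that covers many near-incidences, but avoids much closer ones, forces a smooth function to have an approximate critical point with a Hessian of large rank. Such points are rare.

Several other ingredients are borrowed:

- Squared linear forms are used as slacks in [5].
- Comparing two slack levels follows the corruption method [12, 3, 13].
- The frequency splitting is the high–low method of incidence geometry [7, 4].
- We use Maurey's sampling argument in Section 2 and a Kleitman–Winston fingerprint [9] in Section 4.

### Two standard tools

**Factorization** (Yannakakis [17], with Farkas' lemma). Suppose $\dim P\ge1$ and $\operatorname{xc}(P)=R$. Then there are nonnegative functions $f_1,\dots,f_R$ on the vertices of $P$ such that every affine function that is nonnegative on $P$ agrees on the vertices with a nonnegative combination of the $f_i$.

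**Chernoff bound** (Tropp [16]). Let $Y_j$ be independent positive semidefinite $D\times D$ random matrices with $\|Y_j\|\le b$ and $\|\sum_j\mathbb EY_j\|\le\mu$. Then
$$\Pr\Big[\Big\|\sum_jY_j\Big\|\ge t\Big]\le D\,2^{-t/b}\qquad\text{for }t\ge6\mu. \tag{1}$$
We also use the scalar case $D=1$.

Unmarked matrix norms are operator norms, and $\|\cdot\|_F$ is the Frobenius norm. We write $\hat u(\theta)=\int u(s)e^{-i\theta s}\,ds$.

## 2. Proof of Theorem 1

We prove the bound $n/L^{800}$ for all $L$ above a sufficiently large absolute constant $L_0$. The theorem follows on replacing $L$ by $\max(L,L_0)$. We may assume $n\ge L^{800}$. Set
$$\delta=L^{-30},\qquad \tau=\delta^5,$$
and let $\gamma$ be the standard Gaussian measure on $\mathbb R^k$.

By comparing volumes, a $1/(2L)$-separated subset of an $r$-dimensional unit ball has at most $(4L+1)^r\le L^{2r}$ points. In particular,
$$n\le L^{2k}\le e^{L^2/2}. \tag{2}$$

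### 2.1 High and low frequencies

Choose a smooth even function $\hat K:\mathbb R\to[0,1]$ that equals 1 on $[-L^2,L^2]$ and vanishes outside $[-2L^2,2L^2]$. Its inverse transform $K$ is real, and
$$\|K^{(j)}\|_\infty\le(2L^2)^{j+1}\le L^9\qquad(0\le j\le3). \tag{3}$$

Put $c=3/(\delta^2-\tau^2)$, so that $3\delta^{-2}\le c\le4\delta^{-2}$. Define
$$\omega_1(t)=-\tau^{-2}\operatorname{sgn}(t)\mathbf 1_{|t|\le\tau},\qquad
\omega_2(t)=c\big(\delta^{-1}\mathbf 1_{|t|\le\delta}-\tau^{-1}\mathbf 1_{|t|\le\tau}\big).$$
Both functions have integral zero, and
$$\int t\omega_1=-1,\quad \int t^2|\omega_1|\le\tau,\quad
\int t\omega_2=0,\quad\int t^2\omega_2=2,\quad\int|t|^3|\omega_2|\le4\delta.$$

Let $u_j=\omega_j-K*\omega_j$. Expanding $K(s-t)$ in $t$ and using (3) gives
$$\|K'-(\omega_1-u_1)\|_\infty\le L^9\tau\le\delta,\qquad
\|K''-(\omega_2-u_2)\|_\infty\le L^9\delta. \tag{4}$$

Each $\omega_j$ is supported in $[-\delta,\delta]$ and is bounded in absolute value by $\delta^{-10}$. By Plancherel's theorem and (3),
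$$\|u_j\|_2,\ \|u_j\|_\infty\le2\delta^{-10}.$$
Also, $\hat u_j$ vanishes on $[-L^2,L^2]$.

**Lemma 4 (pairs).** For $u\in\{u_1,u_2\}$, the matrix
$$\Gamma_{aa'}=\mathbb E_{x\sim\gamma}\big[u(\langle a,x\rangle)\,u(\langle a',x\rangle)\big]\qquad(a,a'\in A)$$
has norm at most $8\delta^{-20}$.

*Proof.* The diagonal entries are at most $4\delta^{-20}$. For $a\ne a'$, separation gives $1-|\langle a,a'\rangle|\ge1/(2L^2)$. Hence
$$|\theta a+\theta'a'|^2\ge(\theta^2+\theta'^2)/(2L^2).$$
The pair $(\langle a,x\rangle,\langle a',x\rangle)$ has a density with Fourier transform $e^{-|\theta a+\theta'a'|^2/2}$. By Plancherel and Cauchy–Schwarz,
$$|\Gamma_{aa'}|\le\Big(\frac1{2\pi}\int_{|\theta|\ge L^2}|\hat u(\theta)|e^{-\theta^2/(4L^2)}d\theta\Big)^2
\le\|u\|_2^2\,e^{-L^2/2}\le\frac{4\delta^{-20}}n.$$
The last step uses (2). Thus every absolute row sum of the symmetric matrix $\Gamma$ is at most $8\delta^{-20}$. ∎

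### 2.2 Spread distributions and critical points

**Lemma 5.** Let $r\ge1$ be an integer, and let $\nu$ be a probability vector on $A$ with $\max\nu\le L^{-2r}$. Then $r\le k$, and $\Sigma=\sum_a\nu(a)aa^{\mathsf T}$ has an $r\times r$ principal submatrix with least eigenvalue at least $L^{-6}$.

*Proof.* We have $L^{2r}\le n$, so $r\le k$ by (2).

Suppose the $r$-th largest eigenvalue of $\Sigma$ is less than $L^{-4}$. Let $E$ be the span of the top $r-1$ eigenvectors. Then
$$\sum_a\nu(a)\operatorname{dist}(a,E)^2\le kL^{-4}\le L^{-3}.$$
By Markov's inequality, the points within distance $1/(4L)$ of $E$ have mass at least $1/2$. Their projections to $E$ are $1/(2L)$-separated, so there are at most $L^{2(r-1)}$ of them. Their mass is therefore at most $L^{-2}$, a contradiction.

Thus $\Sigma\succeq L^{-4}WW^{\mathsf T}$ for some $k\times r$ matrix $W$ with orthonormal columns. Choose a set $I$ of $r$ rows maximizing $|\det W_I|$. By Cramer's rule, all entries of $WW_I^{-1}$ have absolute value at most 1. Hence
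$$\|W_I^{-1}\|=\|WW_I^{-1}\|\le\sqrt{kr}\le L.$$
It follows that $\Sigma_{I,I}\succeq L^{-4}W_IW_I^{\mathsf T}\succeq L^{-6}\,\mathrm{Id}$. ∎

For a probability vector $f$ on $A$, define
$$U_f(x)=\sum_af(a)K(\langle a,x\rangle).$$
For $1\le r\le k$, let $S(f,r)$ be the set of $x$ such that

- $|\nabla U_f(x)|\le4\delta$, and
- some $r\times r$ principal submatrix of $\nabla^2U_f(x)$ has least eigenvalue at least $L^{-7}$.

**Lemma 6.** $\gamma(S(f,r))\le L^{-2r}$.

*Proof.* Fix the index set $I$ of the submatrix, and fix all coordinates of $x$ outside $I$. Let $S'\subset\mathbb R^I$ be the set of points of this fibre that satisfy both conditions with this $I$.

Tile $\mathbb R^I$ by the standard grid of cubes of side $\ell=L^{-17}$. Each cube has diameter at most $L^{-16}/2$. By (3), the Hessian of $U_f$ is $L^9$-Lipschitz. So throughout any cube meeting $S'$, its $I\times I$ submatrix has least eigenvalue at least $L^{-7}/2$.

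If $y,y'\in S'$ lie in the same cube, then
$$\tfrac12L^{-7}|y-y'|^2\le\langle\nabla_IU_f(y)-\nabla_IU_f(y'),\,y-y'\rangle\le8\delta|y-y'|.$$
The part of $S'$ in each cube therefore has diameter at most $16\delta L^7$, and volume at most $(16\delta L^7)^r$.

The maxima of the Gaussian density over the cubes sum to at most $(1+1/\ell)^r\le(2/\ell)^r$. So $S'$ has Gaussian measure at most $(32\delta L^{24})^r$. Integrate over the other coordinates and sum over the at most $L^r$ choices of $I$. The result is at most $(32L^{-5})^r\le L^{-2r}$. ∎

### 2.3 Choosing the columns

Put $T=\lceil\delta^{-3}\rceil$. Call a probability vector *sparse* if it is the empirical distribution of a $T$-tuple from $A$.

Let $X$ consist of $n$ independent samples from $\gamma$, and let $X'=\{x\in X:|x|\le L\}$. For $0<t\le\infty$, write
$$D_t=\sum_{x\in X'}\sum_{a\in A}\langle a,x\rangle^2\,\mathbf 1_{|\langle a,x\rangle|\le t}.$$

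**Lemma 7.** With positive probability, all of the following hold.

**(a)** For $j=1,2$ and all $z\in\mathbb R^A$,
$$\sum_{x\in X}\Big(\sum_az_au_j(\langle a,x\rangle)\Big)^2\le n\delta^{-21}|z|^2.$$

**(b)** For every sparse $f$ and every $1\le r\le k$,
$$|X\cap S(f,r)|\le6nL^{-2r}+\delta^{-4}.$$

**(c)** $D_\infty\le10n^2$, $\ D_\tau\le10n^2\tau^3$, and $D_\delta\ge n^2\delta^3/20$.

*Proof.* (a) Apply (1) to the matrices $y_xy_x^{\mathsf T}$, where $y_x=(u_j(\langle a,x\rangle))_{a\in A}$. We may take $b=4n\delta^{-20}$ and, by Lemma 4, $\mu=8n\delta^{-20}$. The total failure probability is at most $2n\,2^{-1/(4\delta)}$.

(b) By Lemma 6, (1) and a union bound, the failure probability is at most $kn^T2^{-\delta^{-4}}$.

By (2), both of these probabilities tend to zero as $L\to\infty$.

(c) We have $\mathbb ED_\infty\le n^2$ and $\mathbb ED_\tau\le n^2\tau^3$. So each upper bound fails with probability at most $1/10$.

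For fixed $a$, the standard normal variable $s=\langle a,x\rangle$ satisfies $\mathbb E[s^2\mathbf 1_{|s|\le\delta}]\ge\delta^3/4$. The component of $x$ orthogonal to $a$ is independent of $s$. Its squared norm is at most $L^2-1$ with probability at least $1/2$. Hence $\mathbb ED_\delta\ge n^2\delta^3/8$.

Finally, $D_\delta$ is a sum of $n$ independent variables in $[0,n]$, so its variance is at most $n^3$. By Chebyshev's inequality, the lower bound fails with probability $O(1/(n\delta^6))$. This tends to zero because $n\ge L^{800}$. ∎

Fix such an $X$.

### 2.4 The contribution of one factor

For a probability vector $f$ on $A$, put
$$q_t(f,x)=\sum_af(a)\mathbf 1_{|\langle a,x\rangle|\le t},$$
$$B_f=\{x\in X:\ q_\delta(f,x)\ge\delta^3/L\ \text{ and }\ q_\tau(f,x)\le\tau^2\delta\}.$$
Thus $x\in B_f$ when $f$ has noticeable mass near the hyperplane $x^\perp$, but very little mass much closer to it.

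**Lemma 8.** For every probability vector $f$, with $p=\max f$,
$$|B_f|\le3np\,\delta^{-23}.$$

*Proof.* The claim is trivial if $p\ge\delta^4$. Otherwise, let $r$ be the largest integer with $pL\delta^{-3}\le L^{-2r}$. Then $r\ge1$ and
$$L^{-2r}\le pL^3\delta^{-3}\le p\delta^{-4}. \tag{5}$$

*Step 1: remove the high frequencies.* Define
$$Z_1(x)=\sum_af(a)u_1(\langle a,x\rangle)\,a,\qquad
Z_2(x)=\sum_af(a)u_2(\langle a,x\rangle)\,aa^{\mathsf T}.$$
Apply Lemma 7(a) to each coordinate. Since $|a|=\|aa^{\mathsf T}\|_F=1$ and $\sum_af(a)^2\le p$, we get
$$\sum_{x\in X}\big(|Z_1(x)|^2+\|Z_2(x)\|_F^2\big)\le2np\,\delta^{-21}.$$
Let $B'$ consist of those $x\in B_f$ with $|Z_1(x)|\le\delta$ and $\|Z_2(x)\|_F\le\delta$. Then
$$|B_f\setminus B'|\le2np\,\delta^{-23}. \tag{6}$$
We may assume that $B'$ is nonempty.

*Step 2: the remaining points are approximately critical.* Fix $x\in B'$ and abbreviate $q_t=q_t(f,x)$. By (4),
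$$|\nabla U_f(x)|\le q_\tau/\tau^2+|Z_1(x)|+\delta\le3\delta.$$

Let $\nu$ be $f$ conditioned on $|\langle a,x\rangle|\le\delta$, and put $\Sigma=\sum_a\nu(a)aa^{\mathsf T}$. Again by (4),
$$\Big\|\nabla^2U_f(x)-\frac{cq_\delta}{\delta}\Sigma\Big\|
\le\frac{cq_\tau}{\tau}+\delta+L^9\delta\le2L^{-21}.$$
Here $cq_\delta/\delta\ge3/L$, and $\max\nu\le pL\delta^{-3}\le L^{-2r}$. By Lemma 5, we have $r\le k$, and $\nabla^2U_f(x)$ has an $r\times r$ principal submatrix with least eigenvalue at least $3L^{-7}-2L^{-21}\ge2L^{-7}$.

*Step 3: pass to a sparse vector.* Let $f'$ be the empirical distribution of $T$ independent samples from $f$. For each $x$, (3) gives
$$\mathbb E\Big[|\nabla U_{f'}(x)-\nabla U_f(x)|^2+\|\nabla^2U_{f'}(x)-\nabla^2U_f(x)\|_F^2\Big]
\le\frac{2L^{18}}T\le\frac{\delta^2}2.$$
With probability at least $1/2$, both differences have norm at most $\delta$. If $x\in B'$, Step 2 then gives $x\in S(f',r)$.

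So for some sparse $f'$, at least half of $B'$ lies in $S(f',r)$. By Lemma 7(b), (5) and $np\ge1$,
$$|B'|\le12np\,\delta^{-4}+2\delta^{-4}\le np\,\delta^{-23}.$$
Together with (6), this proves the lemma. ∎

### 2.5 Summing over the factors

Suppose that
$$\langle a,x\rangle^2=\sum_{i=1}^Rf_i(a)g_i(x)\qquad(a\in A,\ x\in X),$$
with all $f_i,g_i$ nonnegative. Discard zero terms and rescale so that each $f_i$ is a probability vector. Then
$$\sum_i\sum_{x\in X'}g_i(x)q_t(f_i,x)=D_t,\qquad \sum_i\sum_{x\in X'}g_i(x)=D_\infty.$$

Let $p_i=\max f_i$. Looking at a row where this maximum is attained gives $g_i(x)\le L^2/p_i$ for all $x\in X'$. By Lemma 8,
$$\sum_{x\in X'\cap B_{f_i}}g_i(x)\le3nL^2\delta^{-23}.$$

Since $q_\delta\le1$, the definition of $B_f$ gives, for every $x\in X$,
$$q_\delta(f_i,x)\le\frac{\delta^3}L+\frac{q_\tau(f_i,x)}{\tau^2\delta}+\mathbf 1_{x\in B_{f_i}}.$$
Multiply by $g_i(x)$ and sum over $i$ and $x\in X'$. Lemma 7(c) yields
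$$\frac{n^2\delta^3}{20}\le\frac{10n^2\delta^3}L+10n^2\delta^4+3RnL^2\delta^{-23}.$$
For large $L$, the first two terms on the right sum to at most $n^2\delta^3/40$. Therefore
$$R\ge\frac{n\delta^{26}}{120L^2}\ge\frac n{L^{800}}.$$
This proves Theorem 1. ∎

## 3. Proof of Theorem 2

For $v\in V$, put $\tilde v=(1,v)$ and $a_v=\tilde v/|\tilde v|$. Let $L=mN^2$, so that $|\tilde v|^2\le L$ and $m+1\le L$.

For $v\ne w$, some $2\times2$ minor of the pair $\tilde v,\tilde w$ is a nonzero integer. Hence
$$\operatorname{dist}(a_v,\mathbb Ra_w)=\frac{|\tilde v\wedge\tilde w|}{|\tilde v|\,|\tilde w|}\ge\frac1L.$$
Apply Theorem 1 and rescale the rows. This gives a $|V|\times|V|$ matrix
$$M=(\langle\tilde v,x\rangle^2)_{v\in V,\,x\in X}$$
with $\operatorname{rk}_+M\ge|V|/(mN)^C$.

Each column of $M$ is a nonnegative polynomial of degree at most two in $v$. So $\operatorname{rk}M\le\binom{m+2}2$, and the factorization theorem gives $\operatorname{xc}(Q(V))\ge\operatorname{rk}_+M$. This proves the main assertion.

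For part 1, take the largest $m$ with $m(m+3)/2\le d$, so that $m=\Theta(\sqrt d)$. Take $N=\lceil n^{1/m}\rceil$, and let $V$ be any $n$ points of the grid.

For part 2, take $V=\{0,1\}^m$. Then $Q(V)$ is linearly isomorphic to $\mathrm{COR}(m)$, because $v$ is the diagonal of $vv^{\mathsf T}$. The upper bound is the number of vertices.

For part 3, use the matrix $M$ with $|V|=n$. For the first claim, take $N=2$ and $m=\lceil\log_2n\rceil$. For the second, take $m=\lceil C/\varepsilon\rceil$ and $N=\lceil n^{1/m}\rceil$. ∎

## 4. Proof of Theorem 3

This section is independent of Section 2. Here $\delta=n^{-2/5}$, and $\lesssim$ hides absolute constants.

Regard $h=(a,b)\in[0,1]^3\times[0,1]$ as the hyperplane $z=b+\langle a,y\rangle$. For a point $x=(y,z)$ of $\Omega=[0,1]^3\times[-1,5]$, put
$$s(h,x)=z-b-\langle a,y\rangle\in[-5,5].$$
For measurable $G\subseteq\Omega$ and $0<t\le1$, let
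$$\rho_t(G,h)=\frac1{2t}\operatorname{vol}\{x\in G:|s(h,x)|\le t\}\in[0,1].$$

The next lemma is the classical $L^2$ smoothing estimate for the Radon transform.

**Lemma 9.** For $0<\tau\le\delta$,
$$\int_{[0,1]^4}|\rho_\delta(G,h)-\rho_\tau(G,h)|\,dh\lesssim\delta^{3/2}.$$

*Proof.* The function $w_a(b)=\int\mathbf 1_G(y,b+\langle a,y\rangle)\,dy$ has Fourier transform $\widehat{\mathbf 1_G}(-\theta a,\theta)$. The quantity $\rho_t(G,(a,b))$ is the average of $w_a$ over $[b-t,b+t]$. This averaging has Fourier multiplier $\sin(t\theta)/(t\theta)$.

The squared difference of the multipliers for $t=\delta$ and $t=\tau$ is at most $4\min(1,|\delta\theta|^4)\le4|\delta\theta|^3$. Apply Plancherel in $b$, and then substitute $\xi=-\theta a$:
$$\int_{[0,1]^4}|\rho_\delta-\rho_\tau|^2\,dh
\lesssim\delta^3\int_{\mathbb R}\int_{\mathbb R^3}|\widehat{\mathbf 1_G}(-\theta a,\theta)|^2|\theta|^3\,da\,d\theta
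\lesssim\delta^3\operatorname{vol}G.$$
Cauchy–Schwarz finishes the proof. ∎

Let $\mathcal D$ be the set of integer powers of 2 in $[n^{-4},1]$. For $F\subseteq H$, define
$$G_\tau(F)=\{x\in\Omega:|s(h,x)|>\tau\text{ for all }h\in F\}.$$

**Lemma 10.** With probability $1-o(1)$, for all $F\subseteq H$ and all $\tau\in\mathcal D$ with $\tau\le\delta$,
$$\sum_{h\in F}\rho_\delta(G_\tau(F),h)\lesssim\tau^{-1}\log^2n.$$

*Proof.* Fix $\tau,\beta\in\mathcal D$ with $\tau\le\delta$. Fix the indices of a subset $J\subseteq H$, and condition on its points. Call $h\in H\setminus J$ *exceptional* if
$$\rho_\delta(G_\tau(J),h)-\rho_\tau(G_\tau(J),h)\ge\beta/2.$$
The number of exceptional points is binomial. By Lemma 9 and Markov's inequality, its mean is $O(n\delta^{3/2}/\beta)=O(1/(\delta\beta))$. By (1), with probability at least $1-n^{-3(|J|+1)}$ this number is
$$O\big(1/(\delta\beta)+(|J|+1)\log n\big). \tag{7}$$
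By a union bound, (7) holds for all $J,\tau,\beta$ simultaneously with probability $1-o(1)$. Assume that it does.

Given $F,\tau,\beta$, build $J\subseteq F$ greedily from the empty set. While some $h\in F$ has $\rho_\tau(G_\tau(J),h)\ge\beta/2$, add it to $J$. Each step removes volume at least $\beta\tau$ from $G_\tau(J)$. So the process stops with $|J|\le6/(\beta\tau)$.

Since $G_\tau(F)\subseteq G_\tau(J)$, every $h\in F$ with $\rho_\delta(G_\tau(F),h)\ge\beta$ either belongs to $J$ or is exceptional. By (7), there are $O(\log n/(\beta\tau))$ such $h$.

Each of the $O(\log n)$ dyadic levels $\beta\in\mathcal D$ therefore contributes $O(\tau^{-1}\log n)$ to the sum. Terms below the lowest level contribute $O(n^{-3})$ in total. ∎

Fix $H$ as in Lemma 10, and let $R=\operatorname{xc}(Q(H))$. For each $x$, the function $s(h,x)^2$ is a nonnegative quadratic polynomial in $h$. The factorization theorem gives
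$$s(h,x)^2=\sum_{i=1}^Rf_i(h)g_i(x)\qquad(h\in H,\ x\in\Omega),$$
with $f_i,g_i\ge0$. For each $x$, choose the nonnegative coefficient vector of least Euclidean norm. This makes the $g_i$ semialgebraic, and hence measurable.

Consider one nonzero term $fg$. Normalize it so that $\max f=1$, which forces $g\le25$. We claim that
$$\sum_{h\in H}\int_\Omega f(h)g(x)\mathbf 1_{|s(h,x)|\le\delta}\,dx\lesssim\delta^2\log^3n. \tag{8}$$

Pairs $(h,x)$ with $\min(f(h),g(x))\le n^{-3}$ contribute at most $50\delta n^{-2}\lesssim\delta^2$. The other pairs are covered by the rectangles $F_u\times E_v$, where
$$F_u=\{h:u<f(h)\le4u\},\qquad E_v=\{x:v<g(x)\le4v\},$$
and $u,v\ge n^{-3}/4$ are integer powers of 4.

Put $\tau=\sqrt{uv}$. On $F_u\times E_v$ we have $s^2\ge fg>\tau^2$, so $E_v\subseteq G_\tau(F_u)$. If $\tau\ge\delta$, the rectangle contributes nothing to (8). Otherwise $\tau\in\mathcal D$, and by Lemma 10 the rectangle contributes at most
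$$16\tau^2\cdot2\delta\sum_{h\in F_u}\rho_\delta(G_\tau(F_u),h)\lesssim\tau\delta\log^2n.$$
For fixed $u$, these bounds form a geometric series in $v$ with sum $O(\delta^2\log^2n)$. There are $O(\log n)$ relevant values of $u$. This proves (8).

Summing (8) over the $R$ terms gives
$$\tfrac23n\delta^3=\sum_{h\in H}\int_\Omega s(h,x)^2\,\mathbf 1_{|s(h,x)|\le\delta}\,dx\lesssim R\,\delta^2\log^3n.$$
Hence $R\gtrsim n\delta/\log^3n=n^{3/5}/\log^3n$. ∎

## 5. Remaining questions

These results do not decide the $O(\sqrt n)$ bound in dimensions 2 through 13. See [2] for recent work related to the polygon case. They also leave open whether every fixed dimension $d$ admits an upper bound $O(n^{1-\varepsilon_d})$ with $\varepsilon_d>0$, and whether $\operatorname{xc}(\mathrm{COR}(m))$ is exactly $2^m$.
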